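\documentclass[aps,pra,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\begin{document}
\title{Quantum circuit complexity in arbitrary architectures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf How far a quantum circuit can be compressed depends on how its gates are arranged. We determine this dependence, up to logarithmic factors, for Haar-random two-qubit gates in every arrangement. Split the gates into groups, and charge $4^w$ for a group that $w$ wires enter. Let $m$ be the least total charge. We prove that the exact circuit complexity lies between $\Omega(m/\log m)$ and $2m$, with probability one, and that approximating the circuit to any fixed fidelity still takes $\Omega(m/\log^2 m)$ gates. For circuits made of connected blocks, the logarithm disappears from the exact bound, which improves the growth rate of Haferkamp \emph{et al.} by a factor of order at least the number of qubits. The proof combines a covering argument with a biased random walk and a martingale estimate.}
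\medskip

The circuit complexity of a unitary is the number of gates in its shortest implementation. It measures the cost of a quantum computation, and it has been proposed as the quantity dual to the growing interior of a black hole~\cite{Susskind}. Brown and Susskind conjectured that the complexity of a generic circuit rises linearly until it is exponentially large in the number $n$ of qubits~\cite{BS}.

Haferkamp, Faist, Kothakonda, Eisert and Yunger Halpern proved this conjecture for exact complexity~\cite{HFKEY}. They considered $R$ Haar-random gates, arranged in blocks of at most $L$ gates, with a backwards light cone in every block. The complexity is then almost surely at least $R/(9L)-n/3$, for exponentially many blocks. Their proof bounds the dimension of the set of unitaries that the arrangement can produce. Shorter proofs and a variant appear in Refs.~\cite{LiShort,Bry}. These arguments credit a whole block with one dimension, however many gates it contains.

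Later work has concentrated on bounds that tolerate errors. Unitary designs yield such bounds~\cite{Models}, and estimates of spectral gaps have established linear growth up to factors polynomial in $n$~\cite{Chen,BaerHaah}. Li removed those factors for all-to-all random circuits, obtaining $\Omega(R/\log R)$ for $R\le 4^n$~\cite{LiGate}. He also found the optimal design depths of all-to-all and one-dimensional brickwork circuits~\cite{LiDesign}. These sharpest results concern particular, homogeneous models.

The question remains what the complexity is in a general arrangement. It need not be close to $\min\{R,4^n\}$. If a few qubits interact only with each other for a long time, their gates can be multiplied together and synthesized afresh. Compilers routinely make such local replacements~\cite{Prasad}. Opportunities for them can overlap and can occur on many scales at once, and subtler shortcuts might exist as well.

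We prove that, for generic gates, all other shortcuts together gain at most logarithmic factors. The complexity is governed by one combinatorial quantity, which can be estimated within a constant factor in polynomial time. The result assumes nothing about light cones, connectivity, geometry or depth.

After fixing definitions, we state the results and outline their proofs. A discussion and an outlook follow. The Methods section contains the central estimate. Appendix~\ref{app:mark} treats the combinatorics, Appendix~\ref{app:main} completes the proofs for unitaries, and Appendix~\ref{app:state} treats states. Appendices~\ref{app:random} and~\ref{app:example} cover randomly placed gates and an example with sublinear growth.

\emph{Preliminaries.} There are $n\ge2$ qubits, labeled by $[n]=\{1,\dots,n\}$. Logarithms written $\log$ have base $2$, and implied constants are absolute unless we say otherwise. Operators carry the inner product $\langle X,Y\rangle=2^{-n}\operatorname{tr}(X^\dagger Y)$.

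\begin{definition}[Architecture and random circuit]
An architecture $A$ is a sequence $e_1,\dots,e_R$ of pairs of qubits, with $R\ge1$. Its random circuit is $U=U_R\cdots U_1$, where the $U_a\in\mathrm{SU}(4)$ are independent and Haar-distributed and $U_a$ acts on $e_a$. We call the index $a$ a gate.
\end{definition}

A competing circuit may use arbitrary gates from $\mathrm U(4)$ on arbitrary pairs. We also grant it ancillas. Let $\mathcal V_r$ be the set of $n$-qubit operators $(1\otimes\bra{0\cdots0})\,V\,(1\otimes\ket{0\cdots0})$, where $V$ is a circuit of at most $r$ gates on the system and any number of ancillas.

\begin{definition}[Complexity and best overlap]
The exact complexity $\C(U)$ is the least $r$ with $U\in\mathcal V_r$. The best overlap attainable with $r$ gates is
\begin{equation}
F_r(U)=\max_{V\in\mathcal V_r}|\langle V,U\rangle| .
\end{equation}
For a state vector $\psi$, we define $\C(\psi)$ and $F_r(\psi)$ in the same way, with the vectors $V\ket{0^n}$ in place of the operators $V$.
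\end{definition}

If $r$ gates approximate $U$ to within $\epsilon$ in operator norm or in normalized Frobenius norm, then $F_r(U)\ge1-\epsilon$. Upper bounds on $F_r$ are therefore lower bounds on approximate complexity. Our constructions use no ancillas, so all results also hold if ancillas are forbidden.

The gates cut the line of each qubit into \emph{wires}, including an initial and a final wire. A wire \emph{enters} a set $D$ of gates if it ends at a gate of $D$ but does not begin at one. The \emph{width} $w(D)$ is the number of wires that enter $D$. Equally many wires leave $D$, so contracting the gates of $D$ gives a tensor with $4^{w(D)}$ entries.

\begin{definition}[Merged size]
The merged size of an architecture is
\begin{equation}\label{eq:m}
m(A)=\min_{\mathcal D}\ \sum_{D\in\mathcal D}4^{w(D)},
\end{equation}
where $\mathcal D$ ranges over all partitions of the gates into nonempty sets.
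\end{definition}

The finest and coarsest partitions show that $16\le m(A)\le\min\{16R,4^n\}$.

\emph{Main result: The merged size determines the complexity.} The first theorem bounds the complexity from both sides.

\begin{theorem}[Complexity in every architecture]\label{thm:main}
Let $A$ be any architecture in which every qubit meets a gate. Let $m=m(A)$, and let $U$ be the random circuit of $A$. With probability one,
\begin{equation}\label{eq:exact}
\frac{m}{1024\log m}\ \le\ \C(U)\ \le\ 2m .
\end{equation}
The upper bound holds for every choice of gates. Moreover, for every $r\ge1$,
\begin{equation}\label{eq:robust}
\E\,F_r(U)=O\!\left(\Big[\frac{r\log^2m}{m}\Big]^{1/4}\right).
\end{equation}
\end{theorem}

Fix $\delta,\eta\in(0,1)$. Markov's inequality turns Eq.~\eqref{eq:robust} into a complexity bound: With probability at least $1-\eta$, no circuit of $1\le r\le c\,(\delta\eta)^4m/\log^2m$ gates reaches overlap $\delta$ with $U$. Here, $c>0$ is an absolute constant.

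One logarithm can be saved in the setting of Ref.~\cite{HFKEY}, and under a weaker hypothesis. A \emph{block} is a run of consecutive gates. It is \emph{connected} if its pairs form a connected graph on $[n]$~\cite{Belkin}. Every block that contains a backwards light cone is connected.

\begin{theorem}[Growth rate for connected blocks]\label{thm:blocks}
Let $A$ consist of $T$ connected blocks of arbitrary sizes. Let $p_j\ge n-1$ be the number of distinct pairs in block $j$, and set $R_*=\min\{\sum_jp_j,\,4^n\}$. Then
\begin{equation}\label{eq:blocks}
\C(U)\ge\frac{R_*}{96}\quad\text{almost surely},\qquad
\E\,F_r(U)=O\!\left(\Big[\frac{r\log(2R_*)}{R_*}\Big]^{1/4}\right)\quad(r\ge1).
\end{equation}
If $T\ge13\log n$, the state $\psi=U\ket{0^n}$ obeys, with $R_{\rm s}=\min\{nT,2^n\}$,
\begin{equation}\label{eq:state}
\C(\psi)\ge\frac{R_{\rm s}}{1000}\quad\text{almost surely},\qquad
\E\,F_r(\psi)=O\!\left(\Big[\frac{r\log R_{\rm s}}{R_{\rm s}}\Big]^{1/4}\right)\quad(r\ge1).
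\end{equation}
\end{theorem}

Suppose that no pair is repeated within a block. Theorem~\ref{thm:blocks} then gives $\C(U)=\Theta(\min\{R,4^n\})$, which is optimal. This case includes staircases, brickworks in every dimension, and sweeps over connected graphs that change from one sweep to the next. For the one-dimensional brickwork, the bound $R/[9n(n-1)]-n/3$ of Ref.~\cite{HFKEY} becomes $\min\{R,4^n\}/96$. Appendix~\ref{app:random} extends the result to gates placed at random on any connected graph.

\emph{High-level overview of the proof of Theorem~\ref{thm:main}.} We select a set of gates whose perturbations move $U$ in mostly different directions. The selection has to avoid places where many gates crowd onto few qubits.

A gate $a$ \emph{crosses} a set $S\subseteq[n]$ if $|e_a\cap S|=1$. A \emph{box} $(S,I)$ consists of a set $S$ of qubits and an interval $I$ of gates, none of which crosses $S$. The box has \emph{size} $|S|$, and it \emph{holds} the gates $a\in I$ with $e_a\subseteq S$. A \emph{marking} is a nonempty set $M$ of gates. It is \emph{$h$-sparse} if, for every $k\ge2$, every box of size $k$ holds at most $h(k)$ marked gates.

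The first step shows that the minimization in Eq.~\eqref{eq:m} is dual, up to constants, to finding a large sparse marking.

\begin{proposition}[Sparse markings]\label{prop:mark}
Every architecture has a marking $M$ that is $h$-sparse for $h(k)=4^k$ and satisfies
\begin{equation}
m(A)/16\le|M|\le2m(A).
\end{equation}
Furthermore, $\C(U)\le|M|$ for every choice of gates. The marking can be found in polynomial time.
\end{proposition}

The second step concerns the directions. Let $\mathcal P(S)$ be the set of the $4^{|S|}-1$ nonidentity Pauli strings supported in $S$. As in Ref.~\cite{HFKEY}, perturbing gate $a$ along $P\in\mathcal P(e_a)$ gives the derivative $iu_{a,P}$, where
\begin{equation}\label{eq:u}
u_{a,P}=U_R\cdots U_{a+1}\,P\,U_a\cdots U_1 .
\end{equation}
Each $u_{a,P}$ is a unit vector in the space of operators. We mix these vectors into a density operator on that space and average its purity over the gates:
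\begin{equation}\label{eq:kappa}
\rho=\frac1{15|M|}\sum_{a\in M}\ \sum_{P\in\mathcal P(e_a)}\ket{u_{a,P}}\bra{u_{a,P}},\qquad \kappa=\E\Tr\rho^2 .
\end{equation}
A small $\kappa$ means that the directions are spread out.

\begin{proposition}[Purity of the tangent directions]\label{prop:purity}
In every architecture, every $h$-sparse marking satisfies
\begin{equation}
\kappa\le\frac4{|M|}\sum_{k=2}^n\frac{h(k)}{4^k}.
\end{equation}
\end{proposition}

For the marking of Proposition~\ref{prop:mark}, each term in the sum is at most $1$, and only $O(\log m)$ terms matter. This is the origin of the logarithm in Eq.~\eqref{eq:exact}. For connected blocks, the terms with $k<n$ decay geometrically.

The last step shows that the single number $\kappa$ controls both exact and approximate complexity.

\begin{proposition}[From purity to complexity]\label{prop:complexity}
Suppose that some marking has $\kappa\le1/\Lambda$, with $\Lambda>0$. Then
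\begin{equation}
\C(U)\ge\frac{\Lambda}{16}\quad\text{almost surely},\qquad
\E\,F_r(U)=O\!\left(\Big[\frac{r\log(n+\Lambda)}{\Lambda}\Big]^{1/4}\right)\quad(r\ge1).
\end{equation}
The same holds for $\psi=U\ket{0^n}$ if $\kappa$ is defined with the vectors $u_{a,P}\ket{0^n}$.
\end{proposition}

\emph{Discussion.} To our knowledge, Theorem~\ref{thm:main} is the first characterization of random circuits' complexity that applies to every architecture. It describes incompressibility, saturation, and the regimes in between. For instance, Appendix~\ref{app:example} exhibits chains on which the complexity grows as a fractional power of the gate count. The theorem also gives a guarantee for compilers. The procedure of Appendix~\ref{app:mark} inspects only the architecture and merges boxes whose unitaries have at most $R$ matrix entries. For almost every choice of gates, its output is within a factor $O(\log m)$ of the shortest exact circuit.

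Theorem~\ref{thm:blocks} improves the main bound of Ref.~\cite{HFKEY} from order $T$ to order at least $nT$, before saturation. In terms of $n$ and $T$ alone, this order is the best possible, because a connected block can have just $n-1$ gates. The theorem also tolerates a constant error, whereas the error tolerated in Ref.~\cite{HFKEY} is not quantified.

The closest work on approximate complexity is Li's~\cite{LiGate}. For all-to-all circuits with $n\le R\le4^n$, Appendix~\ref{app:random} recovers his order $R/\log R$. For the one-dimensional brickwork, the same order follows, away from saturation, by counting from the design depths of Ref.~\cite{LiDesign}. We do not improve on the order in these two models, and those works give much smaller failure probabilities than Markov's inequality does here. Our contribution to the approximate problem is the extension to all architectures, with a matching upper bound up to logarithms.

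Several tools come from earlier work. The passage from the rank of a derivative to exact complexity is that of Ref.~\cite{HFKEY}. Li introduced the idea of letting the gates diffuse and controlling the resulting fluctuations through the tangent vectors~\cite{LiGate}. His proof selects the vectors adaptively, using the randomness of the gates' positions. We damp them with a resolvent, in the spirit of online row sampling~\cite{CMP}, and so need only a purity bound. The biased walk in the Methods section is a form of the standard second-moment walk of random circuits~\cite{NVH,DHB}. Propositions~\ref{prop:mark} and~\ref{prop:purity} are modeled on Frostman's lemma and the energy method of geometric measure theory~\cite{Mattila}.

\emph{Outlook.} We have not closed the logarithmic gap in Eq.~\eqref{eq:exact}. We expect that $\C(U)=\Theta(m(A))$ in every architecture. The case $\gamma=4$ of Appendix~\ref{app:example}, in which all scales contribute equally to Proposition~\ref{prop:purity}, is a natural test. It is also open whether the logarithms are needed at constant error. Finally, our bounds for states assume connected blocks. A formula for states in every architecture would have to account for the limited entanglement at early times.

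\section*{Methods}

We prove Proposition~\ref{prop:purity} by evolving each marked gate backward in time. On average, its Pauli operators spread over a random set of qubits, whose size performs a biased walk. Between two steps of the walk, the set traces out a box. Sparsity then limits how many marked gates it can meet.

Let $\Pi_S$ be the orthogonal projector onto the span of $\mathcal P(S)$, with $\Pi_\emptyset=0$. Let $\mathcal U_a$ be the map $X\mapsto U_aXU_a^\dagger$, which is unitary on the space of operators.

\begin{lemma}[One gate]\label{lem:gate}
If gate $a$ does not cross $S$, then $\mathcal U_a^\dagger\Pi_S\,\mathcal U_a=\Pi_S$. If it does, then
\begin{equation}
\E\,\mathcal U_a^\dagger\Pi_S\,\mathcal U_a=\tfrac15\,\Pi_{S\cup e_a}+\tfrac45\,\Pi_{S\setminus e_a}.
\end{equation}
\end{lemma}

\begin{proof}
In the first case, $\mathcal U_a$ preserves the range of $\Pi_S$. In the second, let $J$ project onto all operators on $S\setminus e_a$. Then $\Pi_S-\Pi_{S\setminus e_a}$ is the tensor product of $J$ with a rank-$3$ projector inside the $15$-dimensional space of traceless operators on $e_a$. This space is irreducible under $\mathrm{SU}(4)$. By Schur's lemma, the average of the tensor product is $\frac3{15}(\Pi_{S\cup e_a}-\Pi_{S\setminus e_a})$. The remaining term $\Pi_{S\setminus e_a}$ is invariant.
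\end{proof}

Fix a gate $b$, and define random sets $\Gamma_b,\Gamma_{b-1},\dots,\Gamma_0$, starting from $\Gamma_b=e_b$. If gate $a$ does not cross $\Gamma_a$, set $\Gamma_{a-1}=\Gamma_a$. Otherwise the walk \emph{moves}: It passes to $\Gamma_a\cup e_a$ with probability $1/5$ and to $\Gamma_a\setminus e_a$ with probability $4/5$. For $a\le b$, write $W=U_b\cdots U_{a+1}$, and let $\mathcal W$ be conjugation by $W$. Applying Lemma~\ref{lem:gate} to the gates $b,b-1,\dots,a+1$ gives
\begin{equation}\label{eq:walk}
\E\,\mathcal W^\dagger\Pi_{e_b}\mathcal W=\E\,\Pi_{\Gamma_a}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:purity}]
For $a\le b$, Eq.~\eqref{eq:u} gives $\langle u_{a,P},u_{b,P'}\rangle=\langle P,\mathcal W^\dagger P'\rangle$. By Eq.~\eqref{eq:walk},
\begin{equation}\label{eq:g}
g_{ab}:=\E\sum_{P,P'}|\langle u_{a,P},u_{b,P'}\rangle|^2=\E\Tr(\Pi_{e_a}\Pi_{\Gamma_a})=\E\big(4^{|e_a\cap\Gamma_a|}-1\big).
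\end{equation}
Thus gate $a$ contributes $15$ if $e_a\subseteq\Gamma_a$, contributes $3$ if it causes a move, and contributes nothing otherwise.

Consider the walk on $\mathbb Z$ that starts at $2$ and steps up with probability $1/5$ and down with probability $4/5$. The successive sizes of $\Gamma$ can be coupled to an initial segment of this walk, stopped at $0$. The walk on $\mathbb Z$ reaches $0$ after $10/3$ steps on average. Without stopping, it climbs $j\ge0$ levels above its starting point with probability $4^{-j}$, and it visits its starting point $5/3$ times on average. Subtracting the visits made after it first reaches $0$, we find that the stopped walk visits a level $k\ge2$ on average
\begin{equation}\label{eq:green}
\tfrac53\big(4^{2-k}-4^{-k}\big)=25\cdot4^{-k}
\end{equation}
times.

Split $\{1,\dots,b\}$ into maximal intervals on which $\Gamma_a$ is constant. Consider one interval, with $\Gamma_a=S$. Only its earliest gate can cross $S$, and the remaining gates form a box with $S$. So the interval contains at most $h(|S|)$ marked gates with $e_a\subseteq S$. With $\beta=\sum_{k=2}^n4^{-k}h(k)$, we obtain
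\begin{equation}\label{eq:row}
\sum_{a\in M,\ a\le b}g_{ab}\le15\cdot25\,\beta+3\cdot\tfrac{10}3=375\beta+10 .
\end{equation}
Extend $g$ symmetrically, and note that $g_{bb}=15$. Since $M$ is nonempty, $h(2)\ge1$, and so $\beta\ge1/16$. Therefore,
\begin{equation}
\kappa=\frac1{225|M|^2}\sum_{a,b\in M}g_{ab}\le\frac{750\beta+5}{225|M|}\le\frac{4\beta}{|M|}.\qedhere
\end{equation}
\end{proof}

\appendix

\section{Sparse markings and merging}\label{app:mark}

In this appendix, ``sparse'' means $h$-sparse with $h(k)=4^k$. We first show that no sparse marking is much larger than the merged size.

\begin{lemma}\label{lem:cut}
A sparse marking has at most $2\cdot4^{w(D)}$ elements in any nonempty set $D$ of gates. Hence $|M|\le2m(A)$.
\end{lemma}

\begin{proof}
Let $w=w(D)$, which is at least $2$. Call a wire \emph{internal} if it begins and ends in $D$. Call a gate of $D$ \emph{outer} if one of its wires is not internal. There are at most $2w$ outer gates.

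Let $S_t$ be the set of qubits whose wire just after position $t$ is internal. Let $x_t$ and $y_t$ count the wires that enter and leave $D$ at gates $\le t$, and put $\ell_t=x_t+y_t$. Then $|S_t|=x_t-y_t$. Since $x_t,y_t\le w$,
\begin{equation}
|S_t|\le\min\{\ell_t,\ 2w-\ell_t\}.
\end{equation}
A gate $t$ that is not outer changes neither $S_t$ nor $\ell_t$. It acts inside $S_t$ if it belongs to $D$, and outside $S_t$ otherwise. So each maximal run of such gates forms a box with its set $S_t$, and this box holds the run's gates from $D$. Different runs have different values of $\ell_t$, since every outer gate increases $\ell_t$. Boxes of size less than $2$ hold no gates. Consequently,
\begin{equation}
|M\cap D|\le2w+\sum_{\ell=2}^{2w-2}4^{\min\{\ell,\,2w-\ell\}}=2w+4^w+\tfrac23(4^w-16)\le2\cdot4^w .
\end{equation}
Summing over an optimal partition proves the second claim.
\end{proof}

We use the synthesis theorem of Shende, Bullock and Markov~\cite{SBM}: For $k\ge2$, every $k$-qubit unitary is a product of one-qubit gates and at most $\frac{23}{48}4^k-\frac32 2^k+\frac43$ CNOT gates. The one-qubit gates can be absorbed into the CNOT gates, or into at most $k$ further gates. So $4^k/2$ two-qubit gates suffice.

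\begin{proof}[Proof of Proposition~\ref{prop:mark}]
\emph{The marking.} Scan $b=1,\dots,R$. Mark gate $b$ unless some box $(S,\{s,\dots,b\})$ with $e_b\subseteq S$ already holds $4^{|S|}$ marked gates. Call such a box a \emph{witness} for $b$. The first gate is marked. The marking is sparse at every stage, as one sees by truncating any box at its last marked gate.

The gates held by a witness connect $S$. Otherwise the witness would split into two boxes of positive sizes $k$ and $k'$, holding at most $4^k+4^{k'}<4^{k+k'}$ marked gates. Hence $S$ is the connected component of $e_b$ in the graph formed by $e_s,\dots,e_b$. Only $O(R^2)$ boxes need to be examined, so the scan takes polynomial time.

\emph{The partition.} Now scan backward. Given boxes $B_1,\dots,B_{i-1}$, let $b_i$ be the last unmarked gate that none of them holds. Choose a witness $B_i=(S_i,\{s_i,\dots,b_i\})$ for it. Stop when every unmarked gate is held by a chosen box. Note that $b_1>b_2>\cdots$. Let $D_i$ be the set of gates held by $B_i$ but by no $B_j$ with $j<i$. We claim that
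\begin{equation}\label{eq:claims}
|M\cap D_i|\ge\tfrac{15}{16}\,4^{|S_i|}\qquad\text{and}\qquad w(D_i)\le|S_i| .
\end{equation}

For the first claim, list the indices $j<i$ with $s_j\le b_i$ as $j_1,\dots,j_p$, in nondecreasing order of $s_j$. No other earlier box shares a gate with $B_i$. Gate $b_i$ lies in the interval of each $B_{j_q}$ but is not held by it, so $e_{b_i}$ is disjoint from each $S_{j_q}$. Define
\begin{equation}
S'_q=(S_i\cap S_{j_q})\setminus(S_{j_1}\cup\dots\cup S_{j_{q-1}}),\qquad
I_q=\{\max(s_i,s_{j_q}),\dots,b_i\}.
\end{equation}
The interval $I_q$ lies within the intervals of $B_i,B_{j_1},\dots,B_{j_q}$. Its gates cross none of these boxes' qubit sets, and so do not cross $S_q'$. Thus $(S_q',I_q)$ is a box.

Consider a gate held by $B_i$ and by some $B_{j_q}$, and take $q$ minimal. The gate lies in $I_q$ and avoids $S_{j_1},\dots,S_{j_{q-1}}$, so $(S'_q,I_q)$ holds it. The $S'_q$ are disjoint subsets of $S_i\setminus e_{b_i}$. By sparsity, the number of marked gates that $B_i$ shares with earlier boxes is at most
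\begin{equation}
\sum_{q:\ |S'_q|\ge2}4^{|S'_q|}\le4^{|S_i|-2}.
\end{equation}
Since $B_i$ holds $4^{|S_i|}$ marked gates, the first claim follows.

For the second claim, suppose that a gate of $B_i$ is also held by $B_j$, with $j<i$. Any later gate of $B_i$ that shares a qubit with it meets $S_j$ and lies in the interval of $B_j$. So $B_j$ holds that gate too. Along the line of each qubit in $S_i$, the gates of $B_i$ are consecutive, and $D_i$ therefore consists of an initial run of them. At most one wire per qubit enters $D_i$, which proves the claim.

The $D_i$ are disjoint, and every gate outside them is marked. Complete them to a partition with singletons, each of which costs $16$. By Eq.~\eqref{eq:claims}, $m(A)\le16|M|$. Lemma~\ref{lem:cut} gives $|M|\le2m(A)$.

\emph{The short circuit.} For $i=1,2,\dots$ in turn, we replace the gates of $D_i$ by their product, placed at position $b_i$. This does not change $U$. Indeed, the products formed earlier sit at positions after $b_i$. So every gate still present at positions $s_i,\dots,b_i$ either belongs to $D_i$ or acts outside $S_i$, and the two kinds commute. The product acts on $S_i$ and can be synthesized with $4^{|S_i|}/2\le|M\cap D_i|$ gates. Each gate outside the $D_i$ is marked and is kept as it is. In total, at most $|M|$ gates are used.
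\end{proof}

\section{Proof of Proposition~\ref{prop:complexity} and of the bounds for unitaries}\label{app:main}

We treat unitaries and states together. Let $f$ map the list of gates to $U$, or to $U\ket{0^n}$, and let $\mathcal H$ be the corresponding Hilbert space. In the second case, replace $\mathcal V_r$ by $\mathcal V_r\ket{0^n}$. All elements of $\mathcal V_r$ have norm at most $1$.

Index the $N=15|M|$ pairs $(a,P)$ by $j$, and let $\partial_j$ be the derivative along $U_a\mapsto e^{i\epsilon P}U_a$. Since $P^2=1$,
\begin{equation}\label{eq:derivs}
\partial_jf=iu_j,\qquad\partial_j^2f=-f ,
\end{equation}
where the $u_j\in\mathcal H$ are the unit vectors that define $\rho$.

A circuit of $r$ gates touches at most $2r$ ancillas. Padding with identity gates, we see that $\mathcal V_r$ is the union of at most $(n+2r)^{2r}$ smooth images of $\mathrm U(4)^r$.

\begin{lemma}[Exact complexity]\label{lem:exact}
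Almost surely, $f\notin\mathcal V_r$ for all $r<1/(16\kappa)$.
\end{lemma}

\begin{proof}
At some list of gates, $\Tr\rho^2\le\kappa$. There, $\rho$ has rank $d\ge1/\kappa$, so $d$ of the $u_j$ are linearly independent. Choose a real-linear map $\pi:\mathcal H\to\mathbb R^d$ such that the derivative of $\pi\circ f$ has rank $d$ at this point. Some $d\times d$ minor of the matrix $(\partial_j(\pi\circ f))_j$ is then a nonzero real-analytic function on the connected manifold $\mathrm{SU}(4)^R$. Its zeros have measure zero. So $\pi\circ f$ is a submersion on an open set of full measure, and preimages of null sets under it are null. If $16r<d$, the set $\pi(\mathcal V_r)$ is null in $\mathbb R^d$, because $\mathrm U(4)^r$ has dimension $16r$.
\end{proof}

The next lemma uses It\^o's formula, the It\^o isometry, and the following standard fact~\cite{RY}. If a continuous real martingale starts at $0$ and has quadratic variation at most $\lambda$, its final value $\xi$ satisfies $\E e^{s\xi}\le e^{s^2\lambda/2}$ for all real $s$.

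\begin{lemma}[Overlap with a finite set]\label{lem:overlap}
For any fixed vectors $v_1,\dots,v_K\in\mathcal H$ of norm at most $1$,
\begin{equation}
\E\max_l|\langle v_l,f\rangle|\le2\,[\kappa\ln(4K)]^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Start from Haar-random gates, and let the marked gates perform independent Brownian motions on $\mathrm{SU}(4)$, with total generator $\frac1{2N}\sum_j\partial_j^2$. The Haar measure is stationary. So, at every time $t$, the quantities $f_t$ and $\rho_t$ have their original distributions. By Eq.~\eqref{eq:derivs} and It\^o's formula,
\begin{equation}
df_t=-\tfrac12f_t\,dt+\frac i{\sqrt N}\sum_ju_j(t)\,dB_j(t),
\end{equation}
where the $B_j$ are independent real Brownian motions. Fix a final time $\tau$. Then
\begin{equation}\label{eq:duhamel}
f_\tau=e^{-\tau/2}f_0+\int_0^\tau dY_t,\qquad dY_t=\frac{i\,e^{(t-\tau)/2}}{\sqrt N}\sum_ju_j(t)\,dB_j(t).
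\end{equation}
The accumulated covariance of $Y$ is the positive operator $Q_t=\int_0^te^{s-\tau}\rho_s\,ds$. The Cauchy--Schwarz inequality and stationarity give $\E\Tr(\rho_s\rho_{s'})\le\kappa$. Hence $\E\Tr Q_\tau^2\le\kappa$.

We now damp the directions in which covariance has already built up. For $\lambda>0$, let $G_t=\lambda(\lambda+Q_t)^{-1}$, which is an adapted process. Split the integral in Eq.~\eqref{eq:duhamel} as $X+Z$, with
\begin{equation}
X=\int_0^\tau G_t\,dY_t,\qquad Z=\int_0^\tau(1-G_t)\,dY_t .
\end{equation}

Differentiating the inverse gives $G_t\dot Q_tG_t=-\lambda\dot G_t$. The real and imaginary parts of $\langle v_l,X\rangle$ therefore come from martingales with quadratic variation at most
\begin{equation}
\int_0^\tau\langle v_l,G_t\dot Q_tG_t\,v_l\rangle\,dt=\lambda\langle v_l,(1-G_\tau)v_l\rangle\le\lambda .
\end{equation}
Let $\xi$ range over the $4K$ variables $\pm\mathrm{Re}\langle v_l,X\rangle$ and $\pm\mathrm{Im}\langle v_l,X\rangle$. Jensen's inequality gives $\exp(s\,\E\max\xi)\le4Ke^{s^2\lambda/2}$ for $s>0$, so $\E\max\xi\le\sqrt{2\lambda\ln(4K)}$. It follows that
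\begin{equation}
\E\max_l|\langle v_l,X\rangle|\le2\sqrt{\lambda\ln(4K)} .
\end{equation}

The remainder $Z$ is small in norm. Since $q^2/(\lambda+q)^2\le q/(4\lambda)$ for $q\ge0$, we have $(1-G_t)^2\le Q_t/(4\lambda)$. Also, $\dot Q_t\ge0$. By the It\^o isometry,
\begin{equation}
\E\|Z\|^2=\E\int_0^\tau\Tr[(1-G_t)^2\dot Q_t]\,dt\le\frac1{4\lambda}\,\E\int_0^\tau\Tr(Q_t\dot Q_t)\,dt=\frac{\E\Tr Q_\tau^2}{8\lambda}\le\frac\kappa{8\lambda}.
\end{equation}
Altogether,
\begin{equation}
\E\max_l|\langle v_l,f\rangle|\le e^{-\tau/2}+2\sqrt{\lambda\ln(4K)}+\sqrt{\kappa/(8\lambda)} .
\end{equation}
Choose $\lambda=\frac14\sqrt{\kappa/\ln(4K)}$, and let $\tau\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:complexity}]
Lemma~\ref{lem:exact} gives the exact bound. The bound on $F_r$ is trivial if $r\ge\Lambda$, so assume that $1\le r<\Lambda$. The group $\mathrm U(4)$ lies in the operator-norm unit ball of a $32$-dimensional real space. For $\epsilon\le1$, it therefore contains an $\epsilon$-net of at most $(3/\epsilon)^{32}$ points. Take $\epsilon=1/(r\Lambda)$, and replace every gate of a competing circuit by a nearest net point. We obtain a $(1/\Lambda)$-net of $\mathcal V_r$ of size
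\begin{equation}
K\le(n+2r)^{2r}(3r\Lambda)^{32r},\qquad\text{so that}\qquad\ln(4K)=O\big(r\log(n+\Lambda)\big).
\end{equation}
Lemma~\ref{lem:overlap} yields $\E F_r\le1/\Lambda+2[\ln(4K)/\Lambda]^{1/4}$, which is the claimed bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the marking from Proposition~\ref{prop:mark}. It gives $\C(U)\le|M|\le2m$. It is $h$-sparse for $h(k)=\min\{4^k,2m\}$. With $k_0=\lfloor\log_4(2m)\rfloor$, and using $m\ge16$,
\begin{equation}
\sum_{k\ge2}4^{-k}h(k)\le(k_0-1)+\tfrac43\le\log m .
\end{equation}
Since $|M|\ge m/16$, Proposition~\ref{prop:purity} gives $\kappa\le64(\log m)/m$. Apply Proposition~\ref{prop:complexity} with $\Lambda=m/(64\log m)$. In any partition, the initial wire of each qubit enters some part, so $n\le m$. Thus $\log(n+\Lambda)=O(\log m)$.
\end{proof}

\begin{proof}[Proof of Eq.~\eqref{eq:blocks}]
Let $M$ be any marking that, within each block, contains at most one gate on each pair. Consider a box $(S,I)$ of size $k$, with $2\le k<n$. Every connected block contains a gate that crosses $S$. So $I$ contains no complete block, and it meets at most two blocks. We may therefore take $h(k)=k(k-1)$ for $k<n$, and $h(n)=|M|$. Since $\sum_{k\ge2}k(k-1)4^{-k}=8/27$, Proposition~\ref{prop:purity} gives
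\begin{equation}\label{eq:kblocks}
\kappa\le\frac{32}{27|M|}+\frac4{4^n}\le\frac6{\min\{|M|,4^n\}} .
\end{equation}
Choose $|M|=\sum_jp_j$, and apply Proposition~\ref{prop:complexity} with $\Lambda=R_*/6$. Note that $n\le2R_*$.
\end{proof}

\section{Proof of the bounds for states}\label{app:state}

We prove Eq.~\eqref{eq:state}. Put $\theta=4/5$. We need one more property of the walk from the Methods section.

\begin{lemma}\label{lem:decay}
Start the walk from a nonempty set $S$, and run it backward through an interval of gates that contains $j$ complete connected blocks. The final set $\Gamma$ satisfies
\begin{equation}
\E\,4^{|\Gamma|}=4^{|S|},\qquad
\E\big[2^{|\Gamma|}\mathbf 1_{\Gamma\ne\emptyset}\big]\le\theta^j\,2^{|S|}+2^{-n}4^{|S|}.
\end{equation}
\end{lemma}

\begin{proof}
On average, a move leaves $4^{|\Gamma|}$ unchanged and multiplies $2^{|\Gamma|}$ by $\theta$. The first identity follows, and so does $2^n\Pr(\Gamma=[n])\le2^{-n}4^{|S|}$. Let $\phi(\Gamma)=2^{|\Gamma|}$, except that $\phi(\emptyset)=\phi([n])=0$. If $\nu$ counts the moves so far, $\theta^{-\nu}\phi(\Gamma)$ is a supermartingale. The sets $\emptyset$ and $[n]$ are absorbing, and a walk that avoids them moves at least once in every connected block. Hence $\E\phi(\Gamma)\le\theta^j2^{|S|}$.
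\end{proof}

In each of the last $\lceil T/2\rceil$ blocks, mark $n-1$ gates that form a spanning tree. Then $|M|\ge nT/4$, and Eq.~\eqref{eq:kblocks} applies. Let $g^{\rm s}_{ab}$ and $\kappa_{\rm s}$ be the analogues of $g_{ab}$ and $\kappa$ for the vectors $u_{a,P}\ket{0^n}$.

Fix marked gates $a\le b$, and write $\ket{\psi_a}=U_a\cdots U_1\ket{0^n}$. The relevant overlaps are $\bra{\psi_a}PW^\dagger P'W\ket{\psi_a}$, and $W$ is independent of $\psi_a$. Summing their squared moduli over $P'$ gives a quadratic form of $\mathcal W^\dagger\Pi_{e_b}\mathcal W$. By Eq.~\eqref{eq:walk},
\begin{equation}
g^{\rm s}_{ab}=\E\sum_{P\in\mathcal P(e_a)}\ \sum_{x\in\mathcal P(\Gamma_a)}|\bra{\psi_a}Px\ket{\psi_a}|^2 ,
\end{equation}
where $\Gamma_a$ is independent of $\psi_a$. The terms with $x=P$ add up to $g_{ab}$, by Eq.~\eqref{eq:g}. In every other term, $\Gamma_a\ne\emptyset$, and $Px$ is a phase times a string $y\in\mathcal P(\Gamma_a\cup e_a)$. Each $y$ arises at most $15$ times.

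For a fixed set $S$, Lemma~\ref{lem:gate} gives
\begin{equation}
\E\sum_{y\in\mathcal P(S)}|\bra{\psi_a}y\ket{\psi_a}|^2=\E\sum_{y\in\mathcal P(\Gamma')}|\bra{0^n}y\ket{0^n}|^2=\E\big(2^{|\Gamma'|}-1\big),
\end{equation}
where $\Gamma'$ results from running the walk from $S$ through the gates $a,\dots,1$.

Let $j_1$ and $j_2$ count the complete blocks in $\{1,\dots,a\}$ and in $\{a+1,\dots,b\}$. The block of $b$ has an index greater than $T/2$, so $j_1+j_2\ge T/2-2$. We apply Lemma~\ref{lem:decay} first with $S=\Gamma_a\cup e_a$, whose size is at most $|\Gamma_a|+2$, and then with $S=e_b$:
\begin{align}
g^{\rm s}_{ab}-g_{ab}
&\le15\,\E\Big[\mathbf 1_{\Gamma_a\ne\emptyset}\big(4\,\theta^{j_1}2^{|\Gamma_a|}+16\cdot2^{-n}4^{|\Gamma_a|}\big)\Big]\nonumber\\
&\le15\big(16\,\theta^{j_1+j_2}+320\cdot2^{-n}\big)\le375\,\theta^{T/2}+4800\cdot2^{-n}.
\end{align}
Averaging over the pairs of marked gates and dividing by $225$ yields
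\begin{equation}
\kappa_{\rm s}\le\kappa+2\theta^{T/2}+22\cdot2^{-n}.
\end{equation}
We have $\theta^{T/4}\le7/T$ for all $T>0$, and $\theta^{T/4}\le1/n$ for $T\ge13\log n$. Equation~\eqref{eq:kblocks} gives $\kappa\le24/(nT)+6\cdot4^{-n}$. Therefore,
\begin{equation}
\kappa_{\rm s}\le\frac{38}{nT}+\frac{24}{2^n}\le\frac{62}{R_{\rm s}} .
\end{equation}
Proposition~\ref{prop:complexity}, with $\Lambda=R_{\rm s}/62$ and $n\le R_{\rm s}$, completes the proof of Theorem~\ref{thm:blocks}. \qed

\section{Randomized architectures}\label{app:random}

\begin{corollary}[Random positions on any graph]
Fix any connected graph on $[n]$. Draw $e_1,\dots,e_R$ independently and uniformly from its edges, and then draw the gates from the Haar measure. Set $R_*=\min\{R,4^n\}$. For all $\eta\in(0,1)$ and $r\ge1$,
\begin{equation}
\Pr\Big(\C(U)\ge\frac{\eta R_*}{96}\Big)\ge1-\eta,\qquad
\E\,F_r(U)=O\!\left(\Big[\frac{r\log(n+R_*)}{R_*}\Big]^{1/4}\right).
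\end{equation}
The constants do not depend on the graph.
\end{corollary}

\begin{proof}
Mark every gate. Repeat the proof of Proposition~\ref{prop:purity}, revealing the positions as the walk proceeds backward. Suppose that the walk has just arrived at a set $S$ of size $k$, with $2\le k<n$. At most $\binom k2$ edges lie inside $S$, and at least one edge crosses $S$. Conditionally on everything revealed so far, the expected number of gates inside $S$ before the next move is thus at most $\binom k2$. The first interval contains, in addition, gate $b$ itself. In both cases, the expected count is at most $k(k-1)$. An interval with $k=n$ contains at most $R$ gates.

The directions of the moves are independent of the positions, so Eq.~\eqref{eq:green} still applies. Hence Eq.~\eqref{eq:row} holds on average over the architecture, with $h(k)=k(k-1)$ for $k<n$ and $h(n)=R$. As in Eq.~\eqref{eq:kblocks}, the average of $\kappa$ is at most $6/R_*$.

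Markov's inequality and Lemma~\ref{lem:exact} give the first claim. The net in the proof of Proposition~\ref{prop:complexity} does not depend on the architecture, and the bound of Lemma~\ref{lem:overlap} is concave in $\kappa$. Jensen's inequality gives the second claim.
\end{proof}

\section{A chain with sublinear growth}\label{app:example}

Fix an integer $\gamma\ge2$, and arrange the qubits on a line. Let $R=\gamma^{n-1}-1$. Let gate $t$ act on $\{j,j+1\}$, where $\gamma^{j-1}$ is the largest power of $\gamma$ that divides $t$. Each bond is thus used $\gamma$ times less often than its left neighbor.

Mark every gate, and consider a box $(S,I)$ of size $k<n$. Split $S$ into maximal segments of the line. The gates within a segment that starts at a qubit $l>1$ occur at multiples of $\gamma^{l-1}$. Between any two such multiples, a gate acts on $\{l-1,l\}$ and crosses $S$. So the segment contributes at most one gate. A segment $\{1,\dots,l\}$ is crossed at least once in every $2\gamma^{l-1}$ consecutive gates, so it contributes fewer than $2\gamma^{k-1}$. We may therefore take $h(k)=3\gamma^{k-1}$, which is also valid for $k=n$.

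Propositions~\ref{prop:purity} and~\ref{prop:complexity}, together with $\C(U)\le\min\{R,4^n\}$, give almost surely
\begin{equation}
\C(U)=\begin{cases}\Theta(R),&\gamma=2,3,\\[2pt] \Theta\big(R^{\log_\gamma4}\big),&\gamma\ge5,\end{cases}
\end{equation}
with constants that depend on $\gamma$. The first $\gamma^{k-1}-1$ gates form the same architecture on $k$ qubits, so these laws also describe the growth in time. At $\gamma=4$, our bounds place $\C(U)$ between $\Omega(R/\log R)$ and $R$.

\begin{thebibliography}{99}
\bibitem{Susskind} L.~Susskind. Computational complexity and black hole horizons. \emph{Fortschr. Phys.} 64, 24 (2016).
\bibitem{BS} A.~R. Brown and L.~Susskind. Second law of quantum complexity. \emph{Phys. Rev. D} 97, 086015 (2018).
\bibitem{HFKEY} J.~Haferkamp, P.~Faist, N.~B.~T. Kothakonda, J.~Eisert, and N.~Yunger Halpern. Linear growth of quantum circuit complexity. \emph{Nature Phys.} 18, 528 (2022). arXiv:2106.05305.
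\bibitem{LiShort} Z.~Li. Short proofs of linear growth of quantum circuit complexity. arXiv:2205.05668 (2022).
\bibitem{Bry} R.~Brylinski and J.-L. Brylinski. A remark on the Brown-Susskind conjecture. arXiv:2609.23221 (2026).
\bibitem{Models} F.~G.~S.~L. Brand\~ao, W.~Chemissany, N.~Hunter-Jones, R.~Kueng, and J.~Preskill. Models of quantum complexity growth. arXiv:1912.04297 (2019).
\bibitem{Chen} C.-F. Chen, J.~Haah, J.~Haferkamp, Y.~Liu, T.~Metger, and X.~Tan. Incompressibility and spectral gaps of random circuits. arXiv:2406.07478 (2024).
\bibitem{BaerHaah} T.~Baer and J.~Haah. Random unitary circuits with constant spectral gap. arXiv:2607.20919 (2026).
\bibitem{LiGate} Z.~Li. One gate at a time: Complexity growth in random quantum circuits. arXiv:2609.17457 (2026).
\bibitem{LiDesign} Z.~Li. Unstructured random circuits form unitary designs quickly. arXiv:2612.28380 (2026).
\bibitem{Prasad} A.~K. Prasad, V.~V. Shende, I.~L. Markov, J.~P. Hayes, and K.~N. Patel. Data structures and algorithms for simplifying reversible circuits. \emph{ACM J. Emerg. Technol. Comput. Syst.} 2, 277 (2006).
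\bibitem{Belkin} D.~Belkin, J.~Allen, S.~Ghosh, C.~Kang, S.~Lin, J.~Sud, F.~Chong, B.~Fefferman, and B.~K. Clark. Approximate $t$-designs in generic circuit architectures. arXiv:2310.19783 (2023).
\bibitem{CMP} M.~B. Cohen, C.~Musco, and J.~Pachocki. Online row sampling. \emph{Theory Comput.} 16 (2020).
\bibitem{NVH} A.~Nahum, S.~Vijay, and J.~Haah. Operator spreading in random unitary circuits. \emph{Phys. Rev. X} 8, 021014 (2018).
\bibitem{DHB} A.~M. Dalzell, N.~Hunter-Jones, and F.~G.~S.~L. Brand\~ao. Random quantum circuits anti-concentrate in log depth. arXiv:2011.12277 (2020).
\bibitem{Mattila} P.~Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}, Ch.~8. Cambridge University Press (1995).
\bibitem{SBM} V.~V. Shende, S.~S. Bullock, and I.~L. Markov. Synthesis of quantum-logic circuits. \emph{IEEE Trans. Comput.-Aided Des.} 25, 1000 (2006).
\bibitem{RY} D.~Revuz and M.~Yor. \emph{Continuous Martingales and Brownian Motion}, 3rd ed., Ch.~IV. Springer (1999).
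\end{thebibliography}
\end{document}
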